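\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bm}{\mathbf m}
\newcommand{\bc}{\mathbf c}
\newcommand{\bv}{\mathbf v}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Sharp $L^p$--$L^q$ local smoothing estimates for curve averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For averages over the dilates of a nondegenerate curve in $\R^n$, we find the optimal order of $L^p\to L^q$ local smoothing, up to the endpoint, for all $n$ and all $1\le p\le q\le\infty$. The case $2\le p=q$ is the theorem of Gan, Maldague and Oh. We also determine, up to the boundary, the $L^p\to L^q$ range of the local helical maximal operator in every dimension. Both results come from a local smoothing inequality in which the average is weighted by a negative power of a positive average of $|f|^2$.
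\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, and let $\gamma:[0,1]\to\R^n$ be a smooth curve which is nondegenerate, meaning that $\det(\gamma'(s),\dots,\gamma^{(n)}(s))$ never vanishes. Given $\chi\in C^\infty(\R)$ supported in $[0,1]$, put
\[
A_tf(x):=\int f(x-t\gamma(s))\chi(s)\,ds.
\]
We ask how many derivatives $A_tf$ has in $L^q$, on average in $t$, when $f\in L^p$. The answer involves the following affine functions of $(\frac1p,\frac1q)$:
\begin{gather*}
\alpha:=\frac{n+1}q-\frac{n-1}p,\qquad \beta:=1-\frac np+\frac{n-1}q,\qquad
\kappa_k:=\frac1k-\Big(n-\frac{k-1}2\Big)\Big(\frac1p-\frac1q\Big),\\
\wt\alpha:=\frac1n\Big(\frac12+\alpha\Big),\qquad \wt\beta:=\frac1n\Big(\frac12+\beta\Big).
\end{gather*}

\begin{theorem}\label{thm:ls}
Let $1\le p\le q\le\infty$ and $\sigma<\sigma(p,q,n):=\min\{\alpha,\beta,\wt\alpha,\wt\beta,\kappa_2,\dots,\kappa_n\}$. Then
\begin{equation}\label{eq:ls}
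\Big(\int_1^2\|A_tf\|_{L^q_\sigma(\R^n)}^q\,dt\Big)^{1/q}\lesssim\|f\|_{L^p(\R^n)},
\end{equation}
with the usual change if $q=\infty$. If $\gamma$ is injective, $\chi\ge0$ and $\chi\not\equiv0$, then \eqref{eq:ls} fails for every $\sigma>\sigma(p,q,n)$.
\end{theorem}

For $2\le p=q$ the exponent is $\min\{\frac1n,\frac1n(\frac12+\frac2p),\frac2p\}$, and Theorem \ref{thm:ls} is the main theorem of Gan--Maldague--Oh \cite{GMO}. Our second result concerns the local helical maximal operator
\[
M_\gamma f(x):=\sup_{1\le t\le2}|A_tf(x)|.
\]

\begin{theorem}\label{thm:max}
Let $\mathcal T_n$ be the closed triangle with vertices
\[
(0,0),\qquad\Big(\frac1n,\frac1n\Big),\qquad Q_n:=\Big(\frac2{3n-1},\frac{2(n-1)}{n(3n-1)}\Big).
\]
Then $M_\gamma$ is bounded from $L^p(\R^n)$ to $L^q(\R^n)$ if $(\frac1p,\frac1q)$ is in the interior of $\mathcal T_n$, or if $p=q>n$. If $\gamma$ is injective, $\chi\ge0$ and $\chi\not\equiv0$, then it is unbounded for $(\frac1p,\frac1q)\notin\mathcal T_n$.
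\end{theorem}

We recall what was known, beginning with $p=q$. Local smoothing was introduced by Sogge \cite{So} in connection with Bourgain's circular maximal theorem \cite{Bo}. The sharp planar estimate is due to Guth--Wang--Zhang \cite{GWZ}. In higher dimensions, sharp estimates for large $p$ were found in \cite{PS,KLO2}. Beltran--Hickman \cite{BH} discovered the restriction $\sigma\le\frac1n(\frac12+\frac2p)$, and \cite{GMO} then settled all $p\ge2$. The maximal bound for $p>n$ was proved in \cite{KLO1,BGHS2} for $n=3$ and in \cite{GMO} for $n=4$. After progress in \cite{OW}, Gan--Oh--Shin \cite{GOS} recently proved it for all $n$.

Less was known for $p<q$. When $n=2$, Theorem \ref{thm:ls} follows from \cite{GWZ} by interpolation, and Theorem \ref{thm:max} is due to Schlag \cite{Sc}; see also \cite{SS}. When $n=3$, Theorem \ref{thm:max} was proved by Beltran--Duncan--Hickman \cite{BDH}, by means of off-diagonal local smoothing estimates. The case $\sigma=0$ of \eqref{eq:ls} is the $L^p$-improving problem, which was treated with Christ's method of refinements \cite{Ch} by Gressman \cite{Gr} and Hickman \cite{Hi}. To our knowledge, Theorem \ref{thm:ls} is new for every $n\ge3$, and Theorem \ref{thm:max} is new for every $n\ge4$.

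\subsection{Main obstacle}
For $n\ge3$ the concave function $\sigma(p,q,n)$ has a corner at
\[
W^1=\Big(\frac{3n-4}{4n(n-1)},\frac{3n^2-5n+4}{4n(n^2-1)}\Big),\qquad\text{where}\quad\alpha=\wt\alpha=\kappa_n=\frac1{2n-2}.
\]
In $\R^3$ this is the estimate $L^{24/5}\to L^6_\sigma$ for $\sigma<\frac14$. There is a similar corner where $\beta=\wt\beta=\kappa_n$. A corner cannot be reached by interpolating between other exponents. At $W^1$ a focusing example, a Knapp example and an example with random signs are all extremal, so a proof has to be efficient for the three at once.

Theorem \ref{thm:max} presents a further difficulty. Sobolev embedding in $t$ costs $\frac1q$ derivatives, and $\wt\alpha<\frac1q$ at $Q_n$ when $n\ge7$. In these dimensions even Theorem \ref{thm:ls} does not give the vertex $Q_n$ by the usual route.

\subsection{Ideas of the proof of Theorem \ref{thm:ls}}
Let $\Delta_R$ localize to frequencies $|\xi|\sim R$, and let $|f|\le1_E$. At its critical exponent, the theorem of \cite{GMO} says that $\iint|A_t\Delta_Rf|^{4n-4}\lessapprox R^{-2}|E|$. We show, roughly, that
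\begin{equation}\label{eq:rough}
\iint_{\{A_t1_E\le\lambda\}}|A_t\Delta_Rf|^{4n-4}\lessapprox\lambda^{2n-4}R^{-2}|E|.
\end{equation}
Thus there is a gain on the curves which spend only a fraction $\lambda$ of their length in $E$. All three examples above are extremal for \eqref{eq:rough}. The precise statement is Theorem \ref{thm:main}.

An $L^p\to L^q$ bound for the positive average controls the size of $\{A_t1_E>\lambda\}$. Inserting it in \eqref{eq:rough} produces a bound at another pair of exponents, in which the original operator norm appears with a power less than $\frac12$. By interpolation we return to the pair we started from, and conclude that the norm there is $\lessapprox1$. The same loop works at a fixed time, in space-time, and for the maximal operator.

\subsection{Remarks}
We do not address the endpoint $\sigma=\sigma(p,q,n)$, or the two off-diagonal sides of $\mathcal T_n$. The only deep result that we quote is the decoupling theorem of Bourgain--Demeter--Guth \cite{BDG}. In particular, the diagonal theorems of \cite{GMO,GOS} are not used, although our argument owes much to the ideas of \cite{GMO}; see Section \ref{sec:compare}.

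\subsection{Organization of the paper}
Section \ref{sec:main} states the main estimate, and Section \ref{sec:red} derives the positive parts of both theorems from it. Section \ref{sec:kak} introduces the planks and proves a Kakeya-type estimate. Section \ref{sec:curve} proves a weighted inequality for the moment curve, which Section \ref{sec:iter} iterates over the scales of a plank. The main estimate is proved in Section \ref{sec:proof}, and Section \ref{sec:sharp} contains the examples. In short,
\[
\text{Propositions \ref{prop:kak} and \ref{prop:curve}}\Longrightarrow\text{Proposition \ref{prop:iter}}\Longrightarrow\text{Theorem \ref{thm:main}}\Longrightarrow\text{Theorems \ref{thm:ls} and \ref{thm:max}}.
\]

\subsection{Notations}\hfill

\noindent$\bullet$ We extend curves smoothly to $\R$. A family of curves is \emph{bounded} if the derivatives of each order $j\ge0$ are uniformly bounded on $\R$, and $|\det(\gamma',\dots,\gamma^{(n)})|$ has a uniform positive lower bound on $[0,1]$. For a bounded family of pairs $(\gamma,\chi)$, the derivatives of $\chi$ of each order are also uniformly bounded.

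\noindent$\bullet$ Implicit constants are uniform over each bounded family. They may depend on $n,p,q$ and on auxiliary parameters $\e,\eta,N$. A constant $C$ in an exponent depends only on $n$. We write $X\lessapprox Y$ if $X\lesssim R^\e Y$ for all $\e>0$.

\noindent$\bullet$ We put $\wh f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$. The operators $\Delta_R$, $R=1,2,4,\dots$, form an inhomogeneous Littlewood--Paley decomposition.

\noindent$\bullet$ $\cD_\rho$ is the set of closed dyadic subintervals of $[0,1]$ of length $\rho$. The left endpoint of $I$ is $s_I$.

\noindent$\bullet$ For a ball or parallelepiped $U\subset\R^n$ centered at $0$, let $|\cdot|_U$ be the norm with unit ball $U$, let $U^*$ be the polar body, and let $w_U$ be the multiple of $(1+|x|_U)^{-n-1}$ with integral one. We write $w_r$ when $U=B(0,r)$. Convolution with $w_U$ always acts in $x$ only.

\section{Weighted local smoothing estimates}\label{sec:main}

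For $g\ge0$, define the positive average at scale $R^{-1}$ by
\[
\bar A^\gamma_Rg(x,t):=\int_0^1g*w_{1/R}(x-t\gamma(s))\,ds.
\]
Our weight is a mean of such averages over small perturbations of $\gamma$.

\begin{theorem}[Main estimate]\label{thm:main}
Fix $\e>0$ and a bounded family of pairs $(\gamma,\chi)$. There is a bounded family of curves $\mathcal F$ with the following property. For each pair $(\gamma,\chi)$ and each $R$ there is a probability measure $\mu$ on $\mathcal F$ such that, with
\[
\cA g:=\int\bar A_R^{\wt\gamma}g\,d\mu(\wt\gamma)+R^{-1}g*w_1,\qquad
\cG_mf(x,t):=\frac{|A_t\Delta_Rf(x)|^{2m-2}}{\big(\cA|f|^2(x,t)\big)^{m-2}},
\]
we have
\begin{align}
\sup_{1\le t\le2}\|\cG_mf(\cdot,t)\|_{L^1(\R^n)}&\lesssim R^{-\frac mn+\e}\|f\|_2^2,\label{eq:main0}\\
\|\cG_mf\|_{L^2(\R^n\times[1,2])}&\lesssim R^{-\frac mn+\e}\|f\|_4^2,\label{eq:main1}\\
\Big\|\sup_{1\le t\le2}\cG_mf(\cdot,t)\Big\|_{L^2(\R^n)}&\lesssim R^{\frac12-\frac mn+\e}\|f\|_4^2\label{eq:main2}
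\end{align}
for all integers $2\le m\le n$ and all nonzero bounded $f$ with compact support.
\end{theorem}

\subsection{Comparison to previous work}\label{sec:compare}
Since $\cA|f|^2\lesssim\|f\|_\infty^2$, the cases $m=2$ and $m=n$ of \eqref{eq:main1} contain the two critical estimates of \cite{GMO}. Our proof follows the architecture of that paper. We take from it the decomposition into multiscale planks, the use of an $L^p(\ell^{p/2})$ norm as the quantity to iterate, and the dichotomy between large and small wave envelopes. The last of these comes from \cite{GWZ}, and the approximation of a thin piece of a cone by a curve comes from \cite{PS}.

The weight plays the role of the wave packet multiplicity in the refined decoupling theorem of \cite{GIOW}. The closest work in this respect is \cite{GOS}, where refined decoupling is used to pass from positive to oscillatory estimates in an induction on the exponent. What we add is a version of the $\ell^{p/2}$ estimate which itself retains the multiplicity (Propositions \ref{prop:curve} and \ref{prop:iter}), and the argument of Section \ref{sec:red} which turns it into off-diagonal bounds.

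\section{Reduction of Theorems \ref{thm:ls} and \ref{thm:max} to the main estimate}\label{sec:red}

In this section we assume Theorem \ref{thm:main}. For functions on $\R^n\times[1,2]$ we use the three norms
\[
\|F\|_{0,q}:=\sup_t\|F(\cdot,t)\|_q,\qquad\|F\|_{1,q}:=\|F\|_{L^q(\R^n\times[1,2])},\qquad\|F\|_{2,q}:=\big\|\sup_t|F(\cdot,t)|\big\|_q.
\]
For $P=(\frac1p,\frac1q)$ with $1\le p\le q\le\infty$, put $d(P)=\frac1p-\frac1q$ and $P^*=(1-\frac1q,1-\frac1p)$. Let $e_i(P)$ be the infimum of the numbers $e$ such that
\[
\|A_t\Delta_Rf\|_{i,q}\lesssim R^e\|f\|_p
\]
holds on every bounded family, and let $e_i^+=\max(e_i,0)$. These definitions also make sense for $n=1$.

Since $|A_t\Delta_Rf|\lesssim R^n|f|*w_1$, we have $e_i\le n$. Each $e_i$ is convex by the Riesz--Thorin theorem, applied after linearizing the supremum if $i=2$. Also,
\begin{equation}\label{eq:basic}
e_i(0,0)\le0,\qquad e_1(P)\le e_0(P)=e_0(P^*),\qquad e_2(P)\le e_1(P)+\tfrac1q.
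\end{equation}
The equality is duality. The last inequality is Sobolev embedding in $t$, because $\partial_tA_t\Delta_Rf$ is a sum of averages of the functions $\partial_j\Delta_Rf$ with cutoffs $-\gamma_j\chi$.

\subsection{Three lemmas}

\begin{lemma}\label{lem:pos}
For $g\ge0$ we have $\|\bar A_R^\gamma g\|_{i,q}\lessapprox R^{e_i^+(P)}\|g\|_p$.
\end{lemma}

\begin{proof}
The curves of a bounded family are uniformly nondegenerate on an interval $[-c,1+c]$. Majorize $1_{[0,1]}$ by a bump function on this interval and reparametrize. This produces a new bounded family of pairs. Choose a nonzero Schwartz function $\varphi\ge0$ with Fourier support in the unit ball, and put $\varphi_R=R^n\varphi(R\,\cdot)$. Then $w_{1/R}\lesssim w_{1/R}*\varphi_R$. Now apply the definition of $e_i$ to the Littlewood--Paley pieces of $g*w_{1/R}*\varphi_R$, all of which have frequency $O(R)$.
\end{proof}

Put $Z_0=(1,1)$, $Z_1=Z_2=(\frac12,\frac12)$, $g_0=g_1=1$, $g_2=\frac12$, and
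\[
\Theta_i(P):=\frac{Z_i+(n-2)P}{2n-2}.
\]

\begin{lemma}\label{lem:loop}
For $i=0,1,2$ we have $e_i(\Theta_i(P))\le\dfrac{-g_i+(n-2)e_i^+(P)}{2n-2}$.
\end{lemma}

\begin{proof}
Call the right side $e$, and write $\Theta_i(P)=(\frac1{p_1},\frac1{q_1})$, so that $2\le p_1\le q_1<\infty$. If $E$ is bounded and $|f|\le1_E$, then
\[
|A_t\Delta_Rf|^{2n-2}\le\cG_nf\cdot(\cA1_E)^{n-2}.
\]
By Lemma \ref{lem:pos} and Minkowski's inequality, $\|\cA1_E\|_{i,q}\lessapprox R^{e_i^+(P)}|E|^{1/p}$. H\"older's inequality and Theorem \ref{thm:main} therefore give
\[
\|A_t\Delta_Rf\|_{i,q_1}\lessapprox R^e|E|^{1/p_1}.
\]
Real interpolation with the $L^\infty$ bound yields $e_i(\lambda\Theta_i(P))\le\lambda e$ for $0<\lambda<1$. Use convexity between $\lambda\Theta_i(P)$ and $2\Theta_i(P)$, where $e_i\le n$, and let $\lambda\to1$.
\end{proof}

\begin{lemma}\label{lem:proj}
Let $i\in\{0,1\}$ and $1\le k<n$. If $e_i(P)\le0$ in dimension $k$, then $e_i(P)\le(n-k)d(P)$ in dimension $n$.
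\end{lemma}

\begin{proof}
At each point, some $k\times k$ minor of $(\gamma',\dots,\gamma^{(k)})$ has size $\gtrsim1$. After splitting $\chi$ into $O(1)$ pieces, reparametrizing and permuting coordinates, we may assume that the first $k$ coordinates of $\gamma$ form a curve $\gamma^\flat$ in a bounded family. Write $x=(x',x'')\in\R^k\times\R^{n-k}$. The kernel of $\Delta_R$ is dominated by $w_{1/R}(x')w_{1/R}(x'')$. Minkowski's and Young's inequalities in $x''$ give
\[
\|A_t\Delta_Rf(x',\cdot)\|_q\lesssim R^{(n-k)d(P)}\bar A_R^{\gamma^\flat}g(x',t),\qquad g(x'):=\|f(x',\cdot)\|_p.
\]
Now apply Lemma \ref{lem:pos} in dimension $k$.
\end{proof}

\subsection{The local smoothing estimate}
For $k\ge1$ put
\[
V_k^0:=\Big(\frac2{k+1},\frac{2(k-1)}{k(k+1)}\Big),\qquad V_k^1:=\Big(\frac1k,\frac{k-1}{k(k+1)}\Big).
\]
Both points have $d=\frac2{k(k+1)}$. They are the critical $L^p$-improving exponents in $\R^k$ from \cite{Ch} and \cite{Gr,Hi}. We need the corresponding bounds uniformly over bounded families, and it is quickest to derive them.

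\begin{proposition}\label{prop:V}
For $i\in\{0,1\}$ and $1\le k\le n$ we have $e_i(V_k^i)\le\frac{2(n-k)}{k(k+1)}$.
\end{proposition}

\begin{proof}
We induct on $n$. If $n=1$, then $V_1^i=(1,0)$ and $A_t$ has a bounded kernel. Let $n\ge2$. Lemma \ref{lem:proj} gives the cases $k<n$. A direct computation shows that
\[
V_n^i=\frac n{n+4}V_{n-1}^i+\frac4{n+4}\Theta_i(V_n^i),\qquad i=0,1.
\]
By convexity and Lemma \ref{lem:loop},
\[
e_i(V_n^i)\le\frac n{n+4}\cdot\frac2{n(n-1)}+\frac4{n+4}\cdot\frac{-1+(n-2)e_i^+(V_n^i)}{2n-2}=\frac{2(n-2)}{(n+4)(n-1)}\,e_i^+(V_n^i).
\]
The last coefficient is less than one and $e_i^+$ is finite. Hence $e_i(V_n^i)\le0$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:ls}]
After summing in $R$, it suffices to show that $-e_1(P)\ge\sigma(p,q,n)$. Put $O^i=\Theta_i(0,0)$ and $W^i=\Theta_i(V_n^i)$. Lemma \ref{lem:loop}, Proposition \ref{prop:V}, the case $m=2$ of \eqref{eq:main0} and \eqref{eq:main1}, and \eqref{eq:basic} give the lower bounds for $-e_1$ in the following table. Each row concerns two points with the same value of $d$. Next to each point we list functions which equal the lower bound there.
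\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c||c|c||c|c}
d&\text{lower bound}&\text{point}&\text{functions}&\text{point}&\text{functions}\\\hline
0&0&(0,0)&\alpha&(1,1)&\beta\\
0&\frac1{2n-2}&O^1&\alpha,\wt\alpha&(O^0)^*&\beta,\wt\beta\\
0&\frac1n&(\frac14,\frac14)&\wt\alpha,\kappa_n&(\frac12,\frac12)&\wt\beta,\kappa_n\\
\frac{n-2}{n(n^2-1)}&\frac1{2n-2}&W^1&\alpha,\wt\alpha,\kappa_n&(W^0)^*&\beta,\wt\beta,\kappa_n\\
\frac2{k(k+1)}&-\frac{2(n-k)}{k(k+1)}&V_k^1&\alpha,\kappa_k,\kappa_{k+1}&(V_k^0)^*&\beta,\kappa_k,\kappa_{k+1}
\end{array}
\]
In the last row $1\le k\le n-1$. Consider the six polygonal paths with vertices
\begin{align*}
&(1)\ \ (0,0),(1,0);&&(4)\ \ (\tfrac12,\tfrac12),(W^0)^*,(V^0_{n-1})^*,\dots,(V_1^0)^*;\\
&(2)\ \ O^1,W^1,V^1_{n-1},\dots,V_1^1;&&(5)\ \ (O^0)^*,(W^0)^*,(V^0_{n-1})^*,\dots,(V_1^0)^*;\\
&(3)\ \ (\tfrac14,\tfrac14),W^1,V^1_{n-1},\dots,V_1^1;&&(6)\ \ (1,1),(1,0).
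\end{align*}
Along each of them $d$ increases from $0$ to $1$. Let $P_j$ be the point of the $j$th path with $d(P_j)=d(P)$. Since $P\in[P_1,P_6]$, it lies on one of the segments $[P_j,P_{j+1}]$. Unless $P=(1,0)$, which is in the table, we may choose this segment to have positive length.

By the table and convexity, one and the same affine function bounds $-e_1$ from below at both $P_j$ and $P_{j+1}$. For $j=1,\dots,5$ this function is, respectively, $\alpha$, $\wt\alpha$, some $\kappa_k$ with $2\le k\le n$, $\wt\beta$, and $\beta$. By convexity it is a lower bound at $P$ as well.
\end{proof}

\subsection{The maximal estimate}
We claim that, for $a\ge0$,
\begin{equation}\label{eq:fix}
e_2(P)\le a\quad\Longrightarrow\quad e_2(Q)\le0,\qquad\text{where }Q:=\frac{P+(a,a)}{1+2na}.
\end{equation}
Define $\vartheta\in[0,1)$ by $\vartheta=(4n-4)a(1-\vartheta)$. Then $Q=(1-\vartheta)P+\vartheta\,\Theta_2(Q)$. By convexity and Lemma \ref{lem:loop},
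\[
e_2(Q)\le(1-\vartheta)a+\vartheta\,\frac{-\frac12+(n-2)e_2^+(Q)}{2n-2}=\frac{\vartheta(n-2)}{2n-2}\,e_2^+(Q),
\]
which proves the claim.

By \eqref{eq:basic}, we may apply \eqref{eq:fix} with $P=V_n^1$, $a=\frac{n-1}{n(n+1)}$, and with $P=(\frac12,\frac12)$, $a=\frac12-\frac1n$. The resulting points $Q$ are $Q_n$ and $(\frac1n,\frac1n)$. Thus $e_2\le0$ on $\mathcal T_n$. Lemma \ref{lem:loop} also gives $e_2<0$ at $\Theta_2(0,0)=(\frac1{4n-4},\frac1{4n-4})$, which lies on the open diagonal side of $\mathcal T_n$. By convexity, $e_2<0$ on that open side and in the interior of $\mathcal T_n$. Summing in $R$ proves the positive part of Theorem \ref{thm:max}, the case $p=q=\infty$ being trivial.

\section{Planks and a Kakeya-type estimate}\label{sec:kak}

Put $\Gamma(s)=(\gamma(s),1)$, so that $\Gamma(s),\Gamma'(s),\dots,\Gamma^{(n)}(s)$ is a basis of $\R^{n+1}$. For $\zeta=(\xi,\xi_{n+1})$ and an interval $J\subset[0,1]$, define
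\[
\phi(s)=\phi_\zeta(s):=\zeta\cdot\Gamma(s),\qquad\|\zeta\|_J:=\sup_J|\phi_\zeta|,\qquad U_J:=\Big\{\sum_{j=1}^ny_j|J|^j\gamma^{(j)}(s_J):|y_j|\le1\Big\}.
\]
The derivatives of $\phi$ depend only on $\xi$.

\begin{lemma}\label{lem:taylor}
\textup{(i)} For every $s\in J$,
\[
\|\zeta\|_J\sim\max_{0\le j\le n}|J|^j|\phi^{(j)}(s)|,\qquad|J|\sup_J|\phi'|\sim\max_{1\le j\le n}|J|^j|\phi^{(j)}(s)|.
\]
\textup{(ii)} For every $a>0$, the set $\{s\in[0,1]:|\phi(s)|\le a\}$ has $O(1)$ components. So does $\{s\in[0,1]:|\phi'(s)|\le a\}$, provided $a\le c|\xi|$ for a small constant $c$.
\end{lemma}

\begin{proof}
(i) Since $|\zeta|\sim\max_{0\le j\le n}|\phi^{(j)}(s)|$, the Taylor polynomial of $\phi$ at $s$ of degree $n$ approximates $\phi$ on $J$ with error $O(|J|\max_j|J|^j|\phi^{(j)}(s)|)$. For short $J$ the first claim follows, because all norms on polynomials of degree at most $n$ are equivalent. For long $J$, pass to a subinterval. The second claim is the same statement for $\phi'$, with $\xi$ in place of $\zeta$.

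(ii) We may assume $\xi\ne0$. Every $s$ has a neighborhood of size $\sim1$ on which some $\phi^{(j)}$, $1\le j\le n$, does not vanish. By Rolle's theorem $\phi'$ has $O(1)$ zeros. If $|\phi'(s)|\le c|\xi|$, then we can take $j\ge2$, and $\phi''$ has $O(1)$ zeros in that neighborhood.
\end{proof}

By duality, part (i) implies
\begin{equation}\label{eq:UJ}
|J|^j\gamma^{(j)}(s)\in CU_J\quad(1\le j\le n),\qquad\gamma(s)-\gamma(s_J)\in CU_J\qquad\text{for }s\in J.
\end{equation}

\subsection{The Kakeya-type estimate}
The next proposition is a Fourier-side form of the wave envelope bounds in \cite{GWZ} and \cite[Section 4]{GMO}.

\begin{proposition}\label{prop:kak}
For $I\in\cD_\rho$, let $H_I\in L^2(\R^{n+1})$ have Fourier support in $\{\|\zeta\|_I\le a\}$. For dyadic $J$ with $|J|\ge\rho$, put $H_J=\sum_{I\subset J}H_I$. Then
\[
\Big\|\sum_IH_I\Big\|_2^2\lesssim\log(2/\rho)\sum_{|J|\ge\rho}\int_{\|\zeta\|_J\le a}|\wh{H_J}(\zeta)|^2\,d\zeta.
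\]
\end{proposition}

\begin{proof}
Fix $\zeta$, and consider the maximal dyadic intervals $J$ of length at least $\rho$ contained in $\{|\phi_\zeta|\le a\}$. Each component of this set contains at most two of them of any given length. By Lemma \ref{lem:taylor} there are therefore $O(\log(2/\rho))$ in all. Every $I$ with $\wh{H_I}(\zeta)\ne0$ lies in exactly one of them, so $\sum_I\wh{H_I}(\zeta)=\sum_J\wh{H_J}(\zeta)$. Apply the Cauchy--Schwarz inequality and integrate in $\zeta$.
\end{proof}

To return to physical space, we use that for $H\ge0$ and a parallelepiped $U$,
\begin{equation}\label{eq:low}
\int_{\xi\in CU^*}|\wh H(\zeta)|^2\,d\zeta\lesssim\|H*w_U\|_2^2.
\end{equation}
Indeed, $\wh{w_{cU}}\ge\frac12$ on $CU^*$ if $c$ is small, and $w_{cU}\lesssim w_U$.

\subsection{Planks}\label{sec:planks}
For $\bc=(c_1,\dots,c_n)\in\R^n$, put $c_0=1$ and
\[
\Phi(\rho):=\max_{0\le j\le n}\rho^j|c_j|\quad(0<\rho\le1),\qquad L_j:=\inf_{0<\rho\le1}\rho^{-j}\Phi(\rho)\quad(0\le j\le n).
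\]
Set $\rho_j:=L_{j-1}/L_j$ for $1\le j\le n$, and $\rho_{n+1}:=1$. Let $\bar\rho_j$ be the dyadic number in $[\rho_j,2\rho_j)$.

\begin{lemma}\label{lem:L}
\textup{(i)} We have $L_0=1$, $L_j\ge|c_j|$, $L_n=\Phi(1)$, $\rho_1\le\dots\le\rho_n\le1$, and $\Phi(\rho)=\max_j\rho^jL_j$.

\textup{(ii)} If $\rho_k<\rho_{k+1}$, then $L_k=|c_k|$.

\textup{(iii)} If $|c_j'-c_j|\le\frac12L_j$ for $1\le j\le n$, then replacing $\bc$ by $\bc'$ changes $\Phi$ and each $L_j$ by a factor in $[\frac12,\frac32]$.
\end{lemma}

\begin{proof}
The sequence $\log L_j$ is an infimum of nondecreasing affine functions of $j$, so it is nondecreasing and concave. Moreover, $\rho^j|c_j|\le\rho^jL_j\le\Phi(\rho)$. Together with the definition, this gives (i). If $\rho_k<\rho<\rho_{k+1}$, then $\rho^jL_j$ is maximal only at $j=k$, which gives (ii). In (iii), the change in $\Phi(\rho)$ is at most $\frac12\max_j\rho^jL_j=\frac12\Phi(\rho)$.
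\end{proof}

From now on $|\bc|\sim R$, and $D=R^\eta$, where $\eta>0$ is small and $R$ is large. By concavity,
\begin{equation}\label{eq:Lm}
L_n\sim R,\qquad(\rho_1\cdots\rho_m)^{-1}=L_m\gtrsim R^{m/n}.
\end{equation}
Define a frequency plank and a norm on $\R^{n+1}$ by
\[
\Omega_s:=\Big\{\zeta:|\phi_\zeta(s)|\le1,\ |\phi_\zeta^{(j)}(s)-c_j|\le\frac{2L_j}D\ (1\le j\le n)\Big\},\qquad\Big|\sum_{j=0}^ny_j\Gamma^{(j)}(s)\Big|_s:=\sum_{j=0}^nL_j|y_j|.
\]
Let $s\in I$. If $|\phi_\zeta^{(j)}(s)|\le2L_j$ for $0\le j\le n$, then $\|\zeta\|_I\lesssim\Phi(|I|)$ by Lemma \ref{lem:taylor}. From this and duality,
\begin{equation}\label{eq:nest}
\Omega_s\subset\{\|\zeta\|_I\le C\Phi(|I|)\},\qquad|I|^j\,|\Gamma^{(j)}(s_I)|_s\lesssim\Phi(|I|)\quad(0\le j\le n).
\end{equation}

\section{Weighted $\ell^{p/2}$-function estimates for the moment curve}\label{sec:curve}

Let $\bm_\ell(u)=(u,u^2,\dots,u^\ell)$. We quote the following theorem of Bourgain--Demeter--Guth \cite{BDG}; see \cite{GLYZ} for a formulation in terms of Fourier supports. For $\ell=1$ it is Plancherel's theorem.

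\begin{theorem}\label{thm:bdg}
Let $\ell\ge1$ and $2\le p\le\ell(\ell+1)$. For $\theta\in\cD_{1/K}$, let $F_\theta$ be a Schwartz function on $\R^\ell$ with Fourier support within $O(K^{-\ell})$ of $\bm_\ell(\theta)$. Then $\|\sum_\theta F_\theta\|_p\lesssim K^\e(\sum_\theta\|F_\theta\|_p^2)^{1/2}$ for every $\e>0$.
\end{theorem}

We only need $p=2\ell$. By Fubini's theorem and Minkowski's inequality, the functions may depend on additional variables. Weights will enter through H\"older's inequality in the form
\begin{equation}\label{eq:holder}
\Big(\sum_\theta x_\theta\Big)^\ell\le\Big(\sum_\theta a_\theta\Big)^{\ell-1}\sum_\theta x_\theta^\ell a_\theta^{1-\ell},\qquad x_\theta\ge0,\ a_\theta>0.
\end{equation}

We also use a known conical version of Theorem \ref{thm:bdg} (see \cite[Section 7]{BGHS1}), whose proof by the method of \cite{PS} is short enough to include. For $\xi=(\xi_0,\dots,\xi_\ell)$ and a polynomial in $u$, write $\xi[\sum p_ju^j]=\sum p_j\xi_j$.

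\begin{lemma}\label{lem:cone}
For $J\in\cD_r$, let $H_J$ be a Schwartz function on $\R^{\ell+1}$ with Fourier support in
\[
\{\xi:\tfrac12\le|\xi_0|\le5,\ |\xi[(u-s_J)^j]|\le Cr^j\ (1\le j\le\ell)\}.
\]
Then $\|\sum_JH_J\|_{2\ell}\lesssim r^{-\e}(\sum_J\|H_J\|_{2\ell}^2)^{1/2}$ for every $\e>0$.
\end{lemma}

\begin{proof}
Fix a small $\eta>0$ and a dyadic $K\sim r^{-\eta}$. By a smooth partition in $\xi_0$, which costs $O(K^\ell)$, we may assume $|\xi_0-b|\le K^{-\ell}$ on all supports, where $|b|\sim1$. Let $I$ be dyadic with $\rho=|I|\ge K^\ell r$, and let $J\subset I$, with $s_J=s_I+\rho v$. By the binomial theorem, on the Fourier support of $H_J$ we have
\[
b^{-1}\rho^{-j}\xi[(u-s_I)^j]=v^j+O(K^{-\ell}),\qquad1\le j\le\ell.
\]
In these coordinates, Theorem \ref{thm:bdg} decouples $I$ into $K$ subintervals at a cost $O(K^\eta)$. We do this $O(1/\eta)$ times, starting from $[0,1]$, and finish with the Cauchy--Schwarz inequality once $\rho<K^\ell r$. The total cost is $O(r^{-C\eta})$.
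\end{proof}

When all weights are equal, the next proposition is essentially the case $p=4m-4$ of the $\ell^{p/2}$ estimate for curves in \cite{GMO}. Its proof combines the broad--narrow method of \cite{BG}, biorthogonality, and an observation from the high/low method \cite{GMW,GM}: the off-diagonal part of a square function has Fourier support near a cone of lower order.

\begin{proposition}\label{prop:curve}
Let $m\ge2$ and $\ell=m-1$. For $\theta\in\cD_{1/K}$, let $a_\theta>0$, and let $F_\theta$ be a Schwartz function on $\R^m$ with Fourier support within $K^{-m-1}$ of $\bm_m(\theta)$. Then, for every $\e>0$,
\[
\int\Big|\sum_\theta F_\theta\Big|^{4\ell}\lesssim K^\e\Big(\sum_\theta a_\theta\Big)^{2\ell-2}\int\Big(\sum_\theta|F_\theta|^{2\ell}a_\theta^{1-\ell}\Big)^2.
\]
\end{proposition}

\begin{proof}
Let $B(K)$ be the best constant in place of $K^\e$. By Cauchy--Schwarz and \eqref{eq:holder}, $B(K)\le K^{2\ell}$. For dyadic $J$ with $|J|\ge1/K$, put
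\[
F_J=\sum_{\theta\subset J}F_\theta,\qquad a_J=\sum_{\theta\subset J}a_\theta,\qquad X_J=\int\Big(\sum_{\theta\subset J}|F_\theta|^{2\ell}a_\theta^{1-\ell}\Big)^2,
\]
and omit the index if $J=[0,1]$. Note that $\sum_{J\in\cD_r}X_J\le X$. If $|J|=r$, the affine map taking $\bm_m(s_J+rv)$ to $\bm_m(v)$ expands distances by $O(r^{-m})$, which is at most $r^{-m-1}$ for small $r$. Hence, for small $r$,
\begin{equation}\label{eq:rescale}
\int|F_J|^{4\ell}\le B(rK)\,a_J^{2\ell-2}X_J.
\end{equation}

Fix a small $\eta>0$, let $K$ be large, and take dyadic $K_0\sim K^{\eta^2}$ and $K_1\sim K^\eta$. Normalize $a=1$, and then add $1/K$ to each $a_\theta$. This doubles $a$ and does not increase $X$. The intervals $\tau\in\cD_{1/K_1}$ now fall into $O(\log K)$ classes according to the dyadic size of $a_\tau$, and we treat each class separately. At a cost $(\log K)^C$, we may thus assume that $F_\theta=0$ outside $M\le K_1$ selected intervals $\tau$, each with $a_\tau\lesssim1/M$. Put $g=\sum_\tau|F_\tau|^2$.

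\emph{Step 1: reduction to $g$.} At a given point, call $J\in\cD_{1/K_0}$ significant if $|F_J|\ge K_0^{-1}\max_{J'}|F_{J'}|$. If at most $2m$ intervals are significant, then $|F|\lesssim\max_J|F_J|$. Otherwise $|F|\le K_0^2\prod_{i=1}^m|F_{J_i}|^{1/m}$ for some intervals $J_1,\dots,J_m$ at mutual distances at least $1/K_0$. Since $|F_{J_i}|^2\le Mg$ and $\frac{4\ell}m=2+\frac{2(m-2)}m$, we get from \eqref{eq:rescale}
\[
\int|F|^{4\ell}\lesssim B(K/K_0)X+K_0^CM^{m-2}\max_{J_1,\dots,J_m}\int g^{m-2}\prod_{i=1}^m|F_{J_i}|^2.
\]
Expand the product into terms $\prod_iF_{\tau_i}\overline{F_{\tau_i'}}$ with $\tau_i,\tau_i'\subset J_i$. The Fourier support of $g^{m-2}$ is within $O(1/K_1)$ of the origin. So a term contributes only if
\[
\Big|\sum_{i=1}^m\big(\bm_m(s_{\tau_i})-\bm_m(s_{\tau_i'})\big)\Big|\lesssim1/K_1.
\]
The $i$th difference is $s_{\tau_i}-s_{\tau_i'}$ times an average of $\bm_m'$ over points of $J_i$. The determinant of these $m$ averages is an average of Vandermonde determinants of one sign, so it has size at least $K_0^{-C}$. Hence $|s_{\tau_i}-s_{\tau_i'}|\lesssim K_0^C/K_1$ for each $i$. By Cauchy--Schwarz the integral is $\lesssim K_0^C\int g^{2m-2}$. Thus
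\begin{equation}\label{eq:step1}
\int|F|^{4\ell}\lesssim B(K/K_0)X+K_0^CM^{\ell-1}\int g^{2\ell}.
\end{equation}

\emph{Step 2: the estimate for $g$.} Write $J\approx J'$ if $J,J'$ are dyadic intervals of equal length in a common selected $\tau$ which do not touch, but whose parents do. Two intervals $\theta,\theta'\subset\tau$ which do not touch lie in exactly one such pair. Therefore
\[
g\le3\sum_\theta|F_\theta|^2+\sum_{\substack{1/K\le r\le1/K_1\\ \text{dyadic}}}\Big|\sum_{J\in\cD_r}H_J\Big|,\qquad H_J:=\sum_{J'\approx J}F_J\overline{F_{J'}}.
\]
By \eqref{eq:holder}, $\int(\sum_\theta|F_\theta|^2)^{2\ell}\lesssim X$.

A point $\xi$ in the Fourier support of $H_J$ is within $2K^{-m-1}$ of $\bm_m(v)-\bm_m(v')$, where $v\in J$ and $r\le|v-v'|\le4r$. In the coordinates $\xi_j'=\xi_{j+1}/((j+1)r)$, $0\le j\le\ell$, this gives
\[
\Big|\xi_j'-\frac1r\int_{v'}^vu^j\,du\Big|\le2K^{-m}\le2r^m.
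\]
So Lemma \ref{lem:cone} applies. Each $J$ has $O(1)$ partners $J'$. Using \eqref{eq:rescale} and H\"older's inequality, we obtain
\[
\Big\|\sum_{J\in\cD_r}H_J\Big\|_{2\ell}^{2\ell}\lesssim K^\e\Big(\sum_J\|F_J\|_{4\ell}^4\Big)^\ell\le K^\e B(rK)\Big(\sum_Ja_J^2\Big)^{\ell-1}X\lesssim K^\e B(rK)M^{1-\ell}X.
\]
Here $J$ runs over subintervals of the selected $\tau$, so that $a_J\lesssim1/M$.

\emph{Step 3: conclusion.} The factor $M^{1-\ell}$ cancels the factor $M^{\ell-1}$ in \eqref{eq:step1}. We have shown that
\[
B(K)\lesssim K^{2\e}\Big(B(K/K_0)+K_0^CK_1^{\ell-1}+K_0^C\max_{K'\le K/K_1}B(K')\Big).
\]
Hence the finite number $e=\limsup_{K\to\infty}\log B(K)/\log K$ satisfies
\[
e\le\max\{(1-\eta^2)e,\ C\eta,\ C\eta^2+(1-\eta)e\}.
\]
If $e>0$, this fails for small $\eta$.
\end{proof}

\section{Weighted $\ell^{p/2}$-function estimates for planks}\label{sec:iter}

Fix $\bc$ and $D=R^\eta$ as in Section \ref{sec:planks}. For $s\in[0,1]$, let $h_s$ be a Schwartz function on $\R^{n+1}$, depending continuously on $s$, with Fourier support in $\Omega_s$. Let $\lambda_s(z)$ be positive and continuous in $(s,z)$, and suppose that
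\begin{equation}\label{eq:slow}
|h_s|^2\le\lambda_s,\qquad\lambda_s(z+z')\le(1+|z'|_s/D)^N\lambda_s(z)\quad\text{for all }z,z'\in\R^{n+1}.
\end{equation}
For a dyadic interval $I$ and $m\ge2$, define
\[
F_I:=\int_Ih_s\,ds,\qquad S_I:=\int_I|h_s|^2\,ds,\qquad\Lambda_I:=\int_I\lambda_s\,ds,\qquad G_I^m:=|F_I|^{2m-2}\Lambda_I^{2-m}.
\]
Again we omit the index if $I=[0,1]$.

\begin{proposition}\label{prop:iter}
Let $2\le m\le n$, and let $R$ be large depending on $\eta$, $N$ and the bounded family. Then
\begin{align}
\|G^m(\cdot,t)\|_{L^1(\R^n)}&\le D^C\rho_2\cdots\rho_m\|S(\cdot,t)\|_{L^1(\R^n)}\quad\text{for every }t,\label{eq:iter0}\\
\|G^m\|_{L^2(\R^{n+1})}&\le D^C\rho_2\cdots\rho_m\|S\|_{L^2(\R^{n+1})},\label{eq:iter1}\\
\big\|\sup_tG^m(\cdot,t)\big\|_{L^2(\R^n)}&\lesssim R^{1/2}\|G^m\|_{L^2(\R^{n+1})}.\label{eq:iter2}
\end{align}
\end{proposition}

We start with some simple properties. When $I$ is divided into $K$ dyadic intervals $I'$ of equal length, Cauchy--Schwarz and \eqref{eq:holder} give
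\begin{equation}\label{eq:triv}
G_I^m\le K^{m-1}\sum_{I'}G_{I'}^m.
\end{equation}
Since $|F_I|^2\le|I|S_I\le|I|\Lambda_I$, we also have
\begin{equation}\label{eq:drop}
G_I^m\le|I|\,G_I^{m-1}\quad(m\ge3),\qquad G_I^2\le|I|\,S_I.
\end{equation}
Finally, there are Schwartz functions $\wt G_I^m$ such that
\begin{equation}\label{eq:band}
\wt G_I^m\sim G_I^m\text{ pointwise},\qquad\operatorname{supp}\wh{\wt G_I^m}\subset\{\|\zeta\|_I\le C\Phi(|I|)\}.
\end{equation}
To see this, fix a Schwartz probability density on $\R^{n+1}$ with compact Fourier support. Let $\varphi_I$ be its push-forward under $y\mapsto\Phi(|I|)^{-1}\sum_{j=0}^ny_j|I|^j\Gamma^{(j)}(s_I)$. By \eqref{eq:nest} and \eqref{eq:slow}, $\Lambda_I^{2-m}*\varphi_I\sim\Lambda_I^{2-m}$. So $\wt G_I^m=(F_I\overline{F_I})^{m-1}(\Lambda_I^{2-m}*\varphi_I)$ has both properties.

For $I=[0,1]$, the Fourier support in \eqref{eq:band} lies in a ball of radius $O(R)$. Bernstein's inequality in $t$ then proves \eqref{eq:iter2}.

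\subsection{One step of the iteration}

\begin{lemma}\label{lem:step}
Let $2\le m\le k\le n$, and let $I\in\cD_\rho$ with $D\rho_k\le\rho\le\rho_{k+1}/D$. Let $K\le D^{1/(n+2)}$ be a large dyadic number, and let $I'$ range over the intervals of $\cD_{\rho/K}$ in $I$. Then
\begin{equation}\label{eq:high}
\|G_I^m\|_2^2\lesssim K^\eta\Big\|\sum_{I'}G_{I'}^m\Big\|_2^2.
\end{equation}
Moreover, let $w=1$, or let $w$ be a translate of $w_U$, where $U=\Phi(\rho)^{-1}U_J$, $J\supset I$ and $|J|\ge K^{n+2}\rho$. Then, for every $t$,
\begin{equation}\label{eq:lowstep}
\int G_I^m(x,t)w(x)\,dx\lesssim K^\eta\sum_{I'}\int G_{I'}^m(x,t)w(x)\,dx.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:L}, $\Phi(\rho)=\rho^k|c_k|$, and $\rho^lL_l\le\Phi(\rho)/D$ for $l\ne k$. Also $\rho^{n+1}R\lesssim\rho\,\Phi(\rho)\le\Phi(\rho)/D$. Let $s=s_I+\rho u\in I$ and $\zeta\in\Omega_s$. Taylor's formula at $s$ gives, for $1\le j\le k$,
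\[
\rho^{k-j}\phi^{(k-j)}(s_I)=\sum_{l=k-j}^n\rho^l\phi^{(l)}(s)\frac{(-u)^{l-k+j}}{(l-k+j)!}+O(\rho^{n+1}R)=\rho^kc_k\Big(\frac{(-u)^j}{j!}+O(D^{-1})\Big).
\]
In other words,
\begin{equation}\label{eq:moment}
\zeta\cdot\bv_j=u^j+O(D^{-1}),\qquad\text{where }\bv_j:=(-1)^jj!\,c_k^{-1}\rho^{-j}\Gamma^{(k-j)}(s_I).
\end{equation}
By \eqref{eq:nest}, $|\bv_j|_s\lesssim1$ for all $s\in I$. Put $\ell=m-1$.

Fix $z\in\R^{n+1}$ and a nonzero Schwartz function $\Psi$ on $\R^m$ with Fourier support in the unit ball. Write $y\bv=\sum_{j=1}^my_j\bv_j$. By \eqref{eq:moment}, the functions
\[
y\mapsto F_{I'}(z+y\bv)\Psi(y/K^{n+2})
\]
have Fourier supports within $O(K^{-n-2})$ of the $K$ consecutive arcs of $\bm_m$. Apply Proposition \ref{prop:curve} to them with the weights $\Lambda_{I'}(z)$, whose sum is $\Lambda_I(z)$. By \eqref{eq:slow}, replacing $z$ by $z+y\bv$ changes each weight by a factor of at most $(1+C|y|/K^{n+2})^N$. Therefore
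\[
\int G_I^m(z+y\bv)^2\,\Psi_-(y/K^{n+2})\,dy\lesssim K^\eta\int\Big(\sum_{I'}G_{I'}^m(z+y\bv)\Big)^2\Psi_+(y/K^{n+2})\,dy,
\]
where $\Psi_\pm(y)=|\Psi(y)|^{4\ell}(1+|y|)^{\pm2N(\ell-1)}$. Integrating in $z$ proves \eqref{eq:high}.

For \eqref{eq:lowstep} we use only $\bv_1,\dots,\bv_\ell$. Since $\ell<k$, these vectors have no $t$-component. In the case of $w_U$, \eqref{eq:UJ} gives $|\bv_j|_U\lesssim(\rho/|J|)^{k-j}\le K^{-n-2}$. So in both cases, replacing $x$ by $x+y\bv$ changes $w(x)$ by a factor of at most $(1+C|y|/K^{n+2})^{n+1}$. Localize as above, now with $y\in\R^\ell$ and $z=(x,t)$. Theorem \ref{thm:bdg} with $p=2\ell$, followed by \eqref{eq:holder}, gives
\[
\Lambda_I(z)^{1-\ell}\int|F_I(z+y\bv)\Psi(y/K^{n+2})|^{2\ell}dy\lesssim K^\eta\sum_{I'}\Lambda_{I'}(z)^{1-\ell}\int|F_{I'}(z+y\bv)\Psi(y/K^{n+2})|^{2\ell}dy.
\]
Multiply by $w(x)$, move $w$ and the weights to the point $z+y\bv$ as before, and integrate in $x$.
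\end{proof}

\subsection{Proof of Proposition \ref{prop:iter}}
Put $\cQ_m(\rho)=\|\sum_{I\in\cD_\rho}G_I^m\|_2$. We claim that
\begin{equation}\label{eq:stage}
\cQ_m(\bar\rho_{k+1})\le D^C\cQ_m(\bar\rho_k),\qquad2\le m\le k\le n.
\end{equation}
Let $K_2$ be the largest dyadic number not exceeding $D^{1/(n+2)}$, and let $K_1$ be the largest one not exceeding $K_2^{\eta/(n+2)}$. Both are comparable to fixed positive powers of $R$.

Suppose $D\rho_k\le\rho\le\rho_{k+1}/D$, and write $H_J^\rho=\sum_{I\in\cD_\rho,\,I\subset J}G_I^m$. By \eqref{eq:band}, Proposition \ref{prop:kak}, Lemma \ref{lem:taylor} and \eqref{eq:low},
\[
\cQ_m(\rho)^2\lesssim\log R\sum_{\substack{\rho\le r\le1\\ \text{dyadic}}}\ \sum_{J\in\cD_r}\big\|H_J^\rho*w_{\Phi(\rho)^{-1}U_J}\big\|_2^2.
\]
If $r\ge K_1^{n+2}\rho$, we use \eqref{eq:lowstep} with $K=K_1$, and then Young's inequality. The inner sum is
\[
\lesssim K_1^{2\eta}\sum_{J\in\cD_r}\|H_J^{\rho/K_1}\|_2^2\le K_1^{2\eta}\cQ_m(\rho/K_1)^2,
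\]
where the last inequality holds because the functions are nonnegative. If $r<K_1^{n+2}\rho$, we use Young's inequality, Cauchy--Schwarz, and \eqref{eq:high} with $K=K_2$. The inner sum is
\[
\le K_1^{n+2}\sum_{I\in\cD_\rho}\|G_I^m\|_2^2\lesssim K_2^{2\eta}\cQ_m(\rho/K_2)^2.
\]
For large $R$ the constants and logarithms are absorbed, and we obtain
\begin{equation}\label{eq:rec}
\cQ_m(\rho)\le\max_{i=1,2}K_i^{2\eta}\cQ_m(\rho/K_i).
\end{equation}

If $\rho_{k+1}\le2D^2\rho_k$, then \eqref{eq:stage} follows from \eqref{eq:triv}. Otherwise, use \eqref{eq:triv} to pass to the largest dyadic scale not exceeding $\rho_{k+1}/D$. Then apply \eqref{eq:rec} until the scale first drops below $D\rho_k$. At that moment it is still at least $\bar\rho_k$, and we finish with \eqref{eq:triv}. The product of the numbers $K_i$ used is at most $1/\rho_k\lesssim R$, so the applications of \eqref{eq:rec} cost $O(D^2)$ in total. This proves \eqref{eq:stage}.

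Applying \eqref{eq:stage} for $k=n,\dots,m$ gives $\|G^m\|_2\le D^C\cQ_m(\bar\rho_m)$. By \eqref{eq:drop} and \eqref{eq:stage},
\[
\cQ_k(\bar\rho_k)\le\bar\rho_k\cQ_{k-1}(\bar\rho_k)\le D^C\rho_k\cQ_{k-1}(\bar\rho_{k-1})\quad(k\ge3),\qquad\cQ_2(\bar\rho_2)\le\bar\rho_2\|S\|_2.
\]
Combining these proves \eqref{eq:iter1}. For \eqref{eq:iter0}, define $\cQ_m$ with the $L^1(\R^n)$ norm at time $t$ instead. Then \eqref{eq:rec} follows directly from \eqref{eq:lowstep} with $w=1$, and the rest is unchanged.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Put $D=R^\eta$ and $D_0=D^{n+2}$, where $\eta$ is small in terms of $\e$ and $n$. For bounded $R$ we take $\mu$ to be the point mass at $\gamma$. The theorem is then trivial, since $\cG_mf\lesssim|f|^2*w_1$. So assume that $R$ is large.

\subsection{Decomposition into planks}
For $|\xi|\sim R$, the vector $(\gamma^{(j)}(s)\cdot\xi)_{j=1}^n$ lies in an annulus $\{|\bc|\sim R\}$. Sort the points of this annulus into $O((\log R)^n)$ classes according to the dyadic sizes of $L_1(\bc),\dots,L_n(\bc)$. Since $|c_j|\le L_j(\bc)$, each class is covered by $O(D^n)$ boxes
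\[
\{\bc':|c_j'-c_j|\le L_j(\bc)/D\ (1\le j\le n)\}
\]
whose centers $\bc$ belong to the class. Index all these boxes by $\nu$; there are at most $D^{n+1}$ of them.

Let $\wt b_\nu$ be a standard bump function which equals one on the $\nu$th box and is supported in its double. The functions $b_\nu=\wt b_\nu\prod_{\nu'<\nu}(1-\wt b_{\nu'})$ sum to one on the annulus. By Lemma \ref{lem:L}(iii), two boxes whose doubles meet have comparable $L_j$. Hence the derivatives of $b_\nu$ of order $r$ in the variables $c_j'/L_j$ are $O(D_0^r)$.

Fix $\nu$, and let $\bc$, $L_j$, $\rho_j$ refer to the center of the $\nu$th box. Define $f_s=k_s*f$ by
\[
\wh{f_s}(\xi)=b_\nu\big(\gamma'(s)\cdot\xi,\dots,\gamma^{(n)}(s)\cdot\xi\big)\wh{\Delta_Rf}(\xi).
\]
Then $A_t\Delta_Rf(x)$ is the sum over $\nu$ of the pieces $\int f_s(x-t\gamma(s))\chi(s)\,ds$. Since $L_j\lesssim R$, integration by parts gives, for every $N$,
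\begin{equation}\label{eq:kernel}
|k_s(x)|\lesssim\omega_s(x):=|T_s|^{-1}\Big(1+\frac{|x|_{T_s}}{D_0}\Big)^{-N},\qquad T_s:=\Big\{\sum_{j=1}^ny_j\gamma^{(j)}(s):|y_j|\le L_j^{-1}\Big\}.
\end{equation}
We take $N$ large in terms of $\eta$.

Suppose that $\rho_2>DD_0\rho_1$. Then $L_1=|c_1|$. For $\xi$ in the support of $\wh{k_s}$, Lemma \ref{lem:L} gives
\[
|\phi'(s)|\sim L_1,\qquad|\phi^{(j+r)}(s)|\lesssim\rho_2^{-r}L_j\quad(1\le j\le n,\ r\ge0);
\]
if $j+r>n$, we use $|\phi^{(j+r)}|\lesssim R\sim L_n$. So each integration by parts in $s$ in the multiplier $\int e^{-it\gamma(s)\cdot\xi}\wh{k_s}(\xi)\chi(s)\,ds$ gains a factor $D_0/(\rho_2L_1)\le1/D$ when $1\le t\le2$. The same holds for its $\xi$-derivatives. Thus the sum $\mathcal Ef$ of all such pieces satisfies $|\mathcal Ef|\lesssim R^{-2}|f|*w_1$, and
\begin{equation}\label{eq:error}
|\mathcal Ef|^{2m-2}(\cA|f|^2)^{2-m}\lesssim R^{-1}|f|^2*w_1
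\end{equation}
for any choice of $\mu$.

For the remaining pieces $\rho_2\le DD_0\rho_1$, and \eqref{eq:Lm} gives
\begin{equation}\label{eq:prod}
\rho_2\cdot(\rho_2\cdots\rho_m)\le D^CR^{-m/n}.
\end{equation}
Choose a Schwartz function $\psi$ with Fourier support in $[-1,1]$ and $|\psi|\ge1$ on $[1,2]$. The functions
\[
h_s(x,t):=\psi(t)\chi(s)f_s(x-t\gamma(s))
\]
have Fourier support in $\Omega_s$. We use the notation of Section \ref{sec:iter} for them.

\subsection{The square function}
The second estimate below corresponds to the $L^4$ square function bound in \cite[Section 9]{GMO}.

\begin{lemma}\label{lem:S}
We have $\sup_t\|S(\cdot,t)\|_1\lesssim\rho_2\|f\|_2^2$ and $\|S\|_2\le D^C\rho_2\|f\|_4^2$.
\end{lemma}

\begin{proof}
We first show that $|\{s\in[0,1]:\wh{k_s}(\xi)\ne0\}|\lesssim\rho_2$ for each $|\xi|\sim R$. We may assume that $\rho_2$ is small, so that $2L_1=2\rho_2L_2\le c|\xi|$. The set lies in $\{|\phi'|\le2L_1\}$, which has $O(1)$ components by Lemma \ref{lem:taylor}(ii). If a component $J$ contains a point $s$ of the set, then Lemmas \ref{lem:L}(iii) and \ref{lem:taylor}(i) give
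\[
|J|^2L_2\le\Phi(|J|)\lesssim1+\max_{1\le j\le n}|J|^j|\phi^{(j)}(s)|\lesssim1+|J|L_1.
\]
Hence $|J|\lesssim(\rho_1\rho_2)^{1/2}+\rho_2\lesssim\rho_2$. By Plancherel's theorem,
\begin{equation}\label{eq:L2}
\int_0^1\|k_s*f\|_2^2\,ds\lesssim\rho_2\|f\|_2^2,
\end{equation}
which proves the first estimate.

On the Fourier support of $|h_s|^2$ we have $|\phi^{(j)}(s)|\le2L_j$ for $0\le j\le n$. Since $\Phi(\bar\rho_1)\lesssim1$, Proposition \ref{prop:kak} gives
\[
\|S\|_2^2\lesssim\log R\sum_{|J|\ge\bar\rho_1}\int_{\|\zeta\|_J\le C}|\wh{S_J}|^2.
\]
For each $J$, put $M_j=\min(L_j,|J|^{-j})$ and $Y_J=\{\sum_{j=1}^ny_j\gamma^{(j)}(s_J):|y_j|\le M_j^{-1}\}$. The sequence $|J|^jM_j$ is log-concave and is largest at $j=0$, so $|J|M_{j+1}\le M_j\le M_{j+1}$. By Taylor's formula, the norms $\max_{1\le j\le n}|\gamma^{(j)}(s)\cdot\xi|/M_j$ are therefore comparable for all $s\in J$.

This has two consequences. First, if $\zeta\in\operatorname{supp}\wh{S_J}$ and $\|\zeta\|_J\le C$, then $\xi\in C'Y_J^*$. So \eqref{eq:low} gives
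\begin{equation}\label{eq:Senv}
\|S\|_2^2\lesssim\log R\sum_{|J|\ge\bar\rho_1}\|S_J*w_{Y_J}\|_2^2.
\end{equation}
Second, $T_s\subset CY_J$ for $s\in J$. By \eqref{eq:UJ}, we also have $\gamma(s)-\gamma(s_J)\in CU_J\subset CY_J$.

Fix $t$ and a dyadic $r\ge\bar\rho_1$. Consider the sublinear operator
\[
\mathcal Sf(J,x):=\Big(\int_J|k_s*f|^2*w_{Y_J}(x-t\gamma(s))\,ds\Big)^{1/2},\qquad(J,x)\in\cD_r\times\R^n.
\]
By \eqref{eq:L2}, $\|\mathcal Sf\|_{\ell^2L^2}^2\lesssim\rho_2\|f\|_2^2$. For an $L^\infty$ bound, let $Y$ be a translate of $Y_J$. Write $f=f_1+f_2$, where $f_1$ is the restriction of $f$ to the concentric dilate $DD_0Y$. By \eqref{eq:kernel} and $T_s\subset CY_J$, we have $|k_s*f_2|\lesssim R^{-1}\|f\|_\infty$ on $Y$. Applying \eqref{eq:L2} to $f_1$, and using $\rho_2\gtrsim R^{-1}$, we get
\[
\int_J\int_Y|k_s*f|^2\,dx\,ds\le D^C\rho_2|Y|\,\|f\|_\infty^2.
\]
Replacing $t\gamma(s)$ by $t\gamma(s_J)$ changes the weight in $\mathcal Sf$ by a factor $O((1+|t|)^{n+1})$. Summing over a tiling by translates $Y$ thus gives
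\[
\|\mathcal Sf\|_\infty^2\le D^C(1+|t|)^{n+1}\rho_2\|f\|_\infty^2.
\]
By Marcinkiewicz interpolation,
\[
\sum_{J\in\cD_r}\|S_J*w_{Y_J}(\cdot,t)\|_2^2\lesssim|\psi(t)|^4\|\mathcal Sf\|_{\ell^4L^4}^4\le D^C|\psi(t)|^4(1+|t|)^C\rho_2^2\|f\|_4^4.
\]
Integrate in $t$, sum over the $O(\log R)$ values of $r$, and use \eqref{eq:Senv}.
\end{proof}

\subsection{The weight}
Define
\[
\lambda_s(x,t):=D_0^{n+1}(1+|t|/D)^{-N}\,|f|^2*\omega_s(x-t\gamma(s)).
\]
By \eqref{eq:kernel} and Cauchy--Schwarz, $|h_s|^2\le\lambda_s$ for large $R$. Adding $\sum_{j=0}^ny_j\Gamma^{(j)}(s)$ to $(x,t)$ changes $t$ by $y_0$, and changes $x-t\gamma(s)$ by $\sum_{j=1}^ny_j\gamma^{(j)}(s)$. So \eqref{eq:slow} holds, with $2N$ in place of $N$.

Since $L_j\lesssim R$, we have $\omega_s\lesssim\omega_s*w_{1/R}$. For $1\le t\le2$, write the variable of $\omega_s$ as $tD_0\sum_jy_jL_j^{-1}\gamma^{(j)}(s)$. This gives
\[
\Lambda(x,t)\le D^C\int_{\R^n}\bar A_R^{\gamma_y}|f|^2(x,t)\,\frac{dy}{(1+|y|)^N},\qquad\gamma_y:=\gamma+D_0\sum_{j=1}^n\frac{y_j}{L_j}\gamma^{(j)}.
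\]
The linear map $y\mapsto\gamma_y(s)-\gamma(s)$ has norm $O(1)$ and determinant of size $\gtrsim R^{-n}$. Hence the region $|y|>D$ contributes at most $R^CD^{n+1-N}|f|^2*w_1\le R^{-1}|f|^2*w_1$.

For $|y|\le D$, the coefficients $D_0y_j/L_j$ are $O(R^{-1/(2n)})$ by \eqref{eq:Lm}. So these curves $\gamma_y$, for all $\gamma$, all large $R$ and all $\nu$, form a bounded family $\mathcal F$. Push the normalized measure $(1+|y|)^{-N}1_{|y|\le D}\,dy$ forward under $y\mapsto\gamma_y$, and let $\mu$ be the average of these measures over $\nu$. Then, for every piece,
\[
\Lambda\le D^C\cA|f|^2\quad\text{on }\R^n\times[1,2].
\]

Write $G^{m,\nu}$ for the function $G^m$ of the $\nu$th piece. Together with \eqref{eq:error}, the last inequality gives
\[
\cG_mf\le D^C\Big(\sum_\nu G^{m,\nu}+R^{-1}|f|^2*w_1\Big)\quad\text{on }\R^n\times[1,2],
\]
where the sum is over the pieces with $\rho_2\le DD_0\rho_1$. Proposition \ref{prop:iter}, Lemma \ref{lem:S} and \eqref{eq:prod} now yield \eqref{eq:main0}--\eqref{eq:main2} with $D^C$ in place of $R^\e$. Since $C$ depends only on $n$, it remains to take $\eta\le\e/C$.\qed

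\section{Sharpness of Theorems \ref{thm:ls} and \ref{thm:max}}\label{sec:sharp}

Let $\gamma$ be injective, so that $|\gamma(s)-\gamma(s')|\sim|s-s'|$ on $[0,1]$. Let $\chi\ge0$ and $\chi(s_0)>0$, and let $I_0$ be a short interval centered at $s_0$. Suppose that \eqref{eq:ls} holds; we show that $\sigma\le\sigma(p,q,n)$. Since $\sigma(p,q,n)\le\frac12$, it suffices to consider $\sigma<1$, $\sigma\ne0$.

\subsection{Positive examples}
These are the standard examples. Let $f\ge0$, $Y\subset\R^n\times[1,2]$ and $|h|\lesssim1/R$. Suppose that for each $(x,t)\in Y$ we have $A_tf\ge a$ on $B(x,1/R)$ and $A_tf(x+h)=0$. Then
\begin{equation}\label{eq:test}
a|Y|^{1/q}\lesssim R^{-\sigma}\|f\|_p.
\end{equation}
For $0<\sigma<1$, this follows from $\|g(\cdot+h)-g\|_q\lesssim|h|^\sigma\|g\|_{L^q_\sigma}$. For $\sigma<0$, it follows from $\|g*\varphi_R\|_q\lesssim R^{-\sigma}\|g\|_{L^q_\sigma}$, where $\varphi_R$ is a smooth probability density adapted to $B(0,1/R)$. Below, $1\ll C\ll C'$ are constants.

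(a) Let $f$ be the indicator of the $C/R$-neighborhood of $-\frac32\gamma(I_0)$. Take $Y=B((0,\frac32),1/R)$ and $a\sim1$, and let $h\perp\gamma'(s_0)$ have length $C'/R$. Short chords of $\gamma$ near $I_0$ are almost parallel to $\gamma'(s_0)$, so $A_tf(x+h)=0$ on $Y$. Then \eqref{eq:test} gives $\sigma\le\alpha$.

(b) Let $f=1_{B(0,C/R)}$, $Y=\{(x,t):\operatorname{dist}(x,t\gamma(I_0))\le1/R\}$ and $a\sim1/R$, with the same $h$. Since $|Y|\sim R^{1-n}$, we get $\sigma\le\beta$.

(c) Let $2\le k\le n$, $\delta=R^{-1/k}$, and
\[
T=\Big\{\sum_{j=1}^ny_j\gamma^{(j)}(s_0):|y_j|\le\max(\delta^j,R^{-1})\Big\},\qquad|T|\sim R^{-n+\frac{k-1}2}.
\]
Take $f=1_{CT}$, $Y=\{(x,t):x-t\gamma(s_0)\in T\}$, $a\sim\delta$ and $h=C'R^{-1}\gamma^{(n)}(s_0)$. Only $|s-s_0|\lesssim\delta$ could contribute to $A_tf(x+h)$. For these $s$, the coordinate $y_n$ of $\gamma(s)-\gamma(s_0)$ is $O(1/R)$, so in fact $A_tf(x+h)=0$. We get $\sigma\le\kappa_k$.

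\subsection{Examples with random signs}
These are variants of the examples in \cite{BGHS1,BH}. Let $\delta=R^{-1/n}$, and let $\{s_l\}$ be a maximal $C\delta$-separated subset of $I_0$. Choose $\xi_l$ orthogonal to $\gamma'(s_l),\dots,\gamma^{(n-1)}(s_l)$, with $|\xi_l|=cR$ and $c$ small. Put $g_l(x)=e^{i\xi_l\cdot x}\varphi(x/\delta)$, where $0\le\varphi\in C_c^\infty$ equals one on the unit ball.

If $|x-t\gamma(s_l)|\le\delta/2$, then only $|s-s_l|\lesssim\delta$ contributes to $A_tg_l(x)$, and the phase varies by $O(c)$ there. Hence $|A_tg_l(x)|\gtrsim\delta$. Also, $\wh{g_l}$ decays rapidly outside $B(\xi_l,1/\delta)$. So for a signed sum $f$ of translates of the $g_l$, \eqref{eq:ls} implies
\[
\|A_tf\|_{1,q}\lesssim R^{-\sigma}\|f\|_p+R^{-N}\quad\text{for every }N.
\]
We choose the signs at random and take expectations, using Khintchine's and Minkowski's inequalities.

(d) Let $f=\sum_l\pm g_l(\cdot+\frac32\gamma(s_l))$. The supports are disjoint, so $\|f\|_p\sim\delta^{(n-1)/p}$. On a ball of radius $\sim\delta$ around $(0,\frac32)$, we have $\mathbb E|A_tf(x)|\gtrsim\delta^{1/2}$. Thus $\delta^{\frac12+\frac{n+1}q}\lesssim R^{-\sigma}\delta^{\frac{n-1}p}$, that is, $\sigma\le\wt\alpha$.

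(e) Let $p<\infty$ and $f=\sum_l\pm g_l$. Then $\mathbb E\|f\|_p\lesssim\delta^{-\frac12+\frac np}$, while $\mathbb E|A_tf(x)|\gtrsim\delta$ on a set of measure $\sim\delta^{n-1}$. This gives $\sigma\le\wt\beta$. If $p=\infty$, the same bound follows from $\sigma\le\alpha=0$.

This completes the proof of Theorem \ref{thm:ls}.

\subsection{The maximal operator}
Suppose that $M_\gamma$ is bounded from $L^p$ to $L^q$. Translation invariance forces $p\le q$. In example (a), $M_\gamma f\gtrsim1$ on $B(0,1/R)$, so $\frac nq\ge\frac{n-1}p$.

Next, we can choose $s_0$ with $\chi(s_0)>0$ so that $\gamma(s_0)$ is not in the span of $\gamma'(s_0),\dots,\gamma^{(n-1)}(s_0)$. Otherwise $\gamma=\sum_{j=1}^{n-1}a_j\gamma^{(j)}$ on an interval, with smooth $a_j$. Differentiating and comparing coefficients would give $a_{n-1}=\dots=a_1=0$ in turn, and then $\gamma'=0$.

For such $s_0$, example (c) with $k=n$ has $M_\gamma f\gtrsim\delta$ on $\bigcup_{1\le t\le2}(t\gamma(s_0)+T)$. This set has measure $\gtrsim\delta^{n(n-1)/2}$, so
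\[
1+\frac{n(n-1)}{2q}\ge\frac{n(n+1)}{2p}.
\]
These three conditions define $\mathcal T_n$, and Theorem \ref{thm:max} is proved.

\end{document}
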